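\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{{\bf Pathwidth, servers, and bounded memory}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic $O(k^2)$-competitive algorithm for the $k$-server problem on every metric space, whose memory and time per request depend on $k$ alone. A second algorithm is $O(k^4)$-competitive, stores $k$ points and $O(k)$ numbers, and takes time polynomial in $k$ per request. The search for such ``real-time'' algorithms goes back to the two-server algorithms of Irani and Rubinfeld and of Chrobak and Larmore from 1991. Both results follow from an embedding theorem: every request sequence can be embedded, online and deterministically, into a graph of pathwidth $k$ so that the optimal cost grows by a factor of only $O(k)$.
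\end{abstract}

\section{Introduction}

In the {\em $k$-server problem} \cite{MMS90}, $k$ servers start at a configuration $X_0$ in a metric space $(M,d)$. Requests $r_1,r_2,\ldots\in M$ arrive one at a time, and some server must visit each of them before the next is revealed. The cost is the total distance traveled, and $\OPT$ denotes the least cost of a schedule that knows the whole sequence. An online algorithm is {\em $\rho$-competitive} if its cost is always at most $\rho\cdot\OPT+c$, where $c$ depends only on $k$ and $X_0$.

The deterministic competitive ratio is now understood. Manasse, McGeoch, and Sleator \cite{MMS90} proved a lower bound of $k$, and Fiat, Rabani, and Ravid \cite{FRR94} gave the first upper bound depending only on $k$. Koutsoupias and Papadimitriou \cite{KP95} showed that the work function algorithm is $(2k-1)$-competitive. Coester, Koutsoupias, and Zbysi\'nski \cite{CKZ26} recently showed that it is $k$-competitive.

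The work function algorithm, however, remembers every point that has ever been requested. Even the implementation of Raghvendra and Sowle \cite{RS22} takes time quadratic in the number of points per request. On an infinite space, such as the plane, neither its memory nor its response time is bounded.

\medskip
\noindent
{\bf Real-time algorithms.}
Consider an algorithm that stores some points and some numbers, and that can query distances among the stored points and the current request. It is a {\em real-time} algorithm if the number of stored items and the number of operations per request are bounded by a function of $k$, independent of $M$ and of the length of the sequence.

\begin{question}\label{q:main}
Is there, for every $k$, a deterministic real-time $k$-server algorithm that is competitive on every metric space?
\end{question}

For $k=2$, Irani and Rubinfeld \cite{IR91} gave a $10$-competitive real-time rule, and they conjectured that it remains competitive for more servers. Chrobak and Larmore \cite{CL91b} obtained ratio $4$ for two servers. Lower bounds for restricted classes of simple two-server rules appear in \cite{Kle94,BL00}. For general $k$, the Double Coverage algorithm is $k$-competitive on the line \cite{CKPV91} and on trees \cite{CL91a}. The $3$-taxi algorithm of Coester and Poon \cite{CP26}, which applies in particular to three servers, keeps only two numbers besides its virtual server positions. The $k$-taxi problem has since been shown to be competitive for all $k$ \cite{CHP26}, but guarantees for that problem are necessarily exponential in $k$ \cite{CK19}.

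With randomization, more is known. The memoryless algorithm {\sc Harmonic} \cite{RS94} is $O(2^k\log k)$-competitive \cite{BG00}, and Huang \cite{Hua26} recently proved a bound polynomial in $k$. The general derandomization of \cite{BBKTW94} does not preserve bounds on memory. The polynomial-time randomized algorithms of Coester and Cosson \cite{CC26} have running times that depend on the size of the space.

We know of no earlier deterministic real-time algorithm that is competitive for all $k$ on all metric spaces. We answer Question \ref{q:main} with a polynomial ratio.

\begin{theorem}\label{thm:main}
For every $k$, there is a deterministic $48k^2$-competitive $k$-server algorithm for all metric spaces that stores $2k$ points and $2^{O(k)}$ numbers, and takes time $2^{O(k)}$ per request.
\end{theorem}

\subsection{Simplifying the request sequence with online embeddings}

A graph of pathwidth $m$ can be built one vertex at a time while only $m$ old vertices stay {\em active}, meaning eligible to receive new edges. Lee and Sidiropoulos \cite{LS13} use this description to embed such graphs into random trees, with distortion independent of the size of the graph. When a vertex becomes inactive, they keep one of its edges and reroute all of its paths through that edge. If the shortest edge were always kept, a single path could collect an unbounded sequence of small detours. Their remedy is to inflate the thresholds that govern the choice, and to decide between the eligible edges by a rank. The repeated losses of one path then have a bounded total.

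We apply this idea to a stream of requests. The active vertices are the points held in memory, and forgetting a point reroutes any offline server waiting there to another stored point. Here no decomposition is given to us, so we must decide which vertex becomes inactive.

The two obvious rules fail. Suppose that we always forget a member of the closest pair. Then $m-1$ obsolete, widely separated points stay in memory forever, while two nearby points, requested alternately, compete for the last slot. Suppose instead that we forget the oldest point. Then $m$ tiny moves of one server make us forget where a distant server is waiting.

\subsection{Results and techniques}

Our main technical result is a rule that works. To state it, we regard the $t$-th request as a new {\em node} $v_t$ located at $r_t$, and we extend $d$ to nodes. Distinct nodes may be at distance zero. For $m\ge k$, let $K_0$ consist of $m$ initial nodes. Each is located at the starting point of a server, and $k$ of them, one per server, form $X_0$.

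\begin{definition}[Composition sequence]\label{def:seq}
A {\em linear width-$m$ composition sequence} for the requests is a sequence $\cK=(K_0,K_1,\ldots)$ in which $K_t$ is obtained by deleting one node from
\[
B_t=K_{t-1}\cup\{v_t\}.
\]
A schedule is {\em confined} to $\cK$ if it starts at $X_0$ and, in each step $t$, its servers move only between nodes of $B_t$, one of them visits $v_t$, and all of them finish in $K_t$. Several servers may share a node. We write $\OPT_\cK$ for the least cost of a confined schedule.
\end{definition}

This is the composition sequence of \cite{LS13}, with requests as vertices. The sets $B_t$ are the bags of a path decomposition of width $m$, and a confined schedule moves within these bags.

\begin{theorem}\label{thm:embed}
There is a deterministic online rule that builds a linear width-$m$ composition sequence $\cK$, storing $m$ points and $O(m)$ numbers and taking time $O(m^2)$ per request, with the following guarantees.
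\begin{enumerate}
\item For $m=k$, we have $\OPT_\cK\le(24k+1)\,\OPT$ on every metric space.
\item Let $0<\varepsilon\le 1$, and suppose that all nonzero distances lie in $[1,\Delta]$. For some $m=O(k\log(2\Delta)/\varepsilon)$, we have $\OPT_\cK\le(1+\varepsilon)\,\OPT$.
\end{enumerate}
\end{theorem}

In place of the randomness in \cite{LS13}, the rule uses a clock. A node may be rerouted to a newer one once its age exceeds their distance. This threshold is inflated to the next point of a dyadic grid, and ties are resolved by ranking the nodes by recency. We show that the detours of any one server then split into geometric sums, whose total is at most three times the elapsed clock time. We also show that the clock never exceeds $4\cdot\OPT$.

The clock resembles the credits in Young's caching algorithm {\sc GreedyDual} \cite{You94}. Merging stored points at doubling scales is familiar from incremental and sliding-window clustering \cite{CCFM04,CSS16}.

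In Section \ref{sec:warmup}, we observe that the work function algorithm needs only bounded memory when it competes against confined schedules. Together with Theorem \ref{thm:embed}, proved in Section \ref{sec:embed}, this gives Theorem \ref{thm:main} and the following variant.

\begin{theorem}\label{thm:aspect}
Let $0<\varepsilon\le1$, and suppose that all nonzero distances lie in $[1,\Delta]$. There is a deterministic $(1+\varepsilon)(2k-1)$-competitive algorithm that stores $O(k\log(2\Delta)/\varepsilon)$ points, and whose total memory and time per request are $(2\log_2(2\Delta)/\varepsilon)^{O(k)}$.
\end{theorem}

In Section \ref{sec:poly}, we remove the exponential dependence on $k$ from Theorem \ref{thm:main}. We maintain a tree on the active nodes, repair it by edge swaps in the manner of Imase and Waxman \cite{IW91}, and run Double Coverage on it.

\begin{theorem}\label{thm:poly}
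For every $k$, there is a deterministic $350k^4$-competitive $k$-server algorithm for all metric spaces that stores $k$ points and $O(k)$ numbers, and takes time $k^{O(1)}$ per request.
\end{theorem}

We do not know whether a real-time algorithm can be $O(k)$-competitive on all metric spaces. Our results also say nothing about the particular rule proposed in \cite{IR91}.

\subsection{Preliminaries}

We assume that $k\ge2$, since one server has no decisions to make. A {\em configuration} is a multiset of $k$ points. We write $Y-y+z$ for the result of replacing one copy of $y$ in $Y$ by $z$. The results quoted below apply to pseudometrics, by identifying points at distance zero.

\medskip
\noindent
{\bf Model of computation.}
Unit time is charged for a distance query, an arithmetic operation, a comparison, or rounding up to an integer or a power of two. Memory is counted between requests, and the algorithm outputs the index of the server to be moved. No information is hidden in the precision of the numbers. If distances are integers bounded by $\Delta$, then the algorithms of Theorems \ref{thm:main} and \ref{thm:poly} need only integers of $O(\log(k\Delta))$ bits; see the end of Section \ref{sec:poly}.

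\medskip
\noindent
{\bf Work functions.}
Let $w_t(Y)$ be the least cost of starting at $X_0$, serving the first $t$ requests, and finishing at $Y$. It satisfies
\begin{equation}\label{eq:wf}
w_t(Y)=\min_{y\in Y}\,\bigl\{w_{t-1}(Y-y+r_t)+d(y,r_t)\bigr\}.
\end{equation}
From configuration $X_{t-1}$, the {\em work function algorithm} serves $r_t$ with a server $x\in X_{t-1}$ minimizing $w_{t-1}(X_{t-1}-x+r_t)+d(x,r_t)$. Since only the order of the ratio matters here, we use the classical bound.

\begin{theorem}[\cite{KP95}]\label{thm:kp}
On every finite metric space, and with any tie-breaking, the work function algorithm has cost at most $(2k-1)\OPT+k^2\diam(X_0)$.
\end{theorem}

\noindent
{\bf Double Coverage.}
View an edge-weighted tree $T$ as a continuous metric space with distance $d_T$. A server is {\em unobstructed} if no other server lies on its path to the request. Among servers at the same point, only one can count as unobstructed. {\em Double Coverage} moves all unobstructed servers toward the request at unit speed until one arrives.

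Let $y_1,\ldots,y_k$ be its positions, and let $z_1,\ldots,z_k$ be any points of $T$. With $\pi$ ranging over permutations, put
\begin{equation}\label{eq:phi}
\Phi=k\min_{\pi}\sum_i d_T(y_i,z_{\pi(i)})+\sum_{i<j}d_T(y_i,y_j).
\end{equation}

\begin{lemma}[\cite{CL91a}]\label{lem:dc}
If some $z_j$ is at the request, then Double Coverage decreases $\Phi$ by at least the total distance that it moves.
\end{lemma}

\section{Warm-up: Work functions on sequences of bounded width}\label{sec:warmup}

We first explain why a composition sequence suffices. The algorithm behaves as if the requests lay in a graph of bounded pathwidth, where the past matters only through the active nodes.

\begin{lemma}\label{lem:wfa}
Given online a linear width-$m$ composition sequence $\cK$, one can serve the requests deterministically at cost at most
\[
(2k-1)\OPT_\cK+k^2\diam(X_0).
\]
The algorithm stores at most $m+k$ points and $\binom{m+2k}{k}$ numbers, and takes time $\binom{m+2k}{k}m^{O(1)}$ per request.
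\end{lemma}

\begin{proof}
We build a graph along with the algorithm. Let $X_t$ be the multiset of nodes occupied by our servers after step $t$, and let $A_t$ be the set of nodes in $K_t$ or $X_t$. Let $G_0$ be the clique on $A_0=K_0$. Obtain $G_t$ from $G_{t-1}$ by joining $v_t$ to every node of $A_{t-1}$. Every edge $pq$ has length $d(p,q)$. In step $t$ we will move one server to $v_t$, so $A_t\subseteq A_{t-1}\cup\{v_t\}$. By induction, each set $A_{t-1}\cup\{v_t\}$ is a clique.

Let $G$ be the final graph. By the triangle inequality, $d_G\ge d$, with equality on edges. A path passing through $v_t$ in $G_t$ can be shortcut by an edge of $A_{t-1}$. Hence each $G_t$ is isometric in $G$, and for every node $z$ of $G_{t-1}$,
\begin{equation}\label{eq:sep}
d_G(z,v_t)=\min_{a\in A_{t-1}}\{d_G(z,a)+d(a,v_t)\}.
\end{equation}

Let $w_t$ be the work function of the requests $v_1,v_2,\ldots$ in the metric $d_G$. We store its values only on configurations of nodes of $A_t$. Initially these are minimum matching costs from $X_0$.

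Suppose that $w_{t-1}$ is known on $A_{t-1}$. For a configuration $Y$ on $A_{t-1}\cup\{v_t\}$ that contains $v_t$, we claim that
\begin{equation}\label{eq:extend}
w_{t-1}(Y)=\min_{a\in A_{t-1}}\{w_{t-1}(Y-v_t+a)+d(a,v_t)\}.
\end{equation}
Each term on the right is the cost of a schedule finishing at $Y$, which gives one inequality. For the other, take an optimal schedule in which servers move only to serve requests and, at the end, to reach $Y$. A server finishing at $v_t$ makes its last move from a node of $G_{t-1}$. By \eqref{eq:sep}, this move can pass through some $a\in A_{t-1}$ at no extra cost. Stopping it at $a$ proves the claim.

Applying \eqref{eq:extend} by induction on the number of copies of $v_t$, we obtain $w_{t-1}$ on all configurations of $A_{t-1}\cup\{v_t\}$. This determines the move of the work function algorithm in $G$, and we make that move. Equation \eqref{eq:wf} then gives $w_t$ on the same configurations, and we discard those not contained in $A_t$. At most $m+k+1$ nodes are involved, so there are at most $\binom{m+2k}{k}$ configurations.

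The run just described is a run of the work function algorithm on the finite space $G$. Its moves follow edges of $G$, so they cost the same in $M$. Each $B_t$ is a clique of $G$, so the optimal cost in $G$ is at most $\OPT_\cK$. Theorem \ref{thm:kp} completes the proof.
\end{proof}

Theorem \ref{thm:main} follows from Lemma \ref{lem:wfa} and the first part of Theorem \ref{thm:embed}, since $(2k-1)(24k+1)\le48k^2$. Theorem \ref{thm:aspect} follows from the second part and the estimate $\binom{m+2k}{k}\le(3em/k)^k$.

\section{Embedding a request sequence into pathwidth $k$}\label{sec:embed}

We now prove Theorem \ref{thm:embed}. Order the nodes by arrival, with the initial nodes first in an arbitrary order, and write $p\prec q$ if $p$ is older than $q$. Let $i(p)$ be the step at which $p$ arrives, with $i(p)=0$ for initial nodes.

The rule maintains a nondecreasing clock. Its value after step $t$ is $\tau_t$, and $\tau_{-1}=\tau_0=0$. The {\em birth time} of a node is the clock value just before it arrives:
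\[
b(p)=\tau_{i(p)-1}.
\]
For $p\prec q$ with $d(p,q)>0$, let $D(p,q)$ be the least number $2^j$, $j\in\mathbb Z$, that is at least $d(p,q)$. Define the {\em deadline}
\[
\theta(p,q)=\text{the least integer multiple of $D(p,q)$ that is at least } b(p)+D(p,q).
\]
If $d(p,q)=0$, put $D(p,q)=0$ and $\theta(p,q)=b(p)$. In both cases,
\begin{equation}\label{eq:deadline}
b(p)+D(p,q)\le\theta(p,q)\le b(p)+4d(p,q).
\end{equation}

Step $t$ of the rule is as follows.

\begin{quote}
Among all pairs $p\prec q$ in $B_t$, choose one with the least deadline. If there are several, choose one whose node $p$ is as new as possible. Set
\[
\tau_t=\max\{\tau_{t-1},\theta(p,q)\}
\qquad\text{and}\qquad K_t=B_t\setminus\{p\}.
\]
We call $q$ the {\em parent} of $p$.
\end{quote}

The rule stores only the active nodes in order, their birth times, and the clock, and it takes time $O(m^2)$. Since it selects the least deadline,
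\begin{equation}\label{eq:cap}
\tau_t\le\max\{\tau_{t-1},\theta(p,q)\}\qquad\text{for all }p\prec q\text{ in }B_t.
\end{equation}

A server waiting at a deleted node will move to its parent, later to the parent of that node, and so on. The next lemma is the heart of the argument. It bounds the total length of these detours, with a constant that depends neither on their number nor on $m$.

\begin{lemma}\label{lem:drift}
Let $p_0,p_1,\ldots,p_h$ be nodes that have arrived by step $t$. Suppose that each $p_l$ with $l<h$ has been deleted by the end of step $t$, with parent $p_{l+1}$. Then
\[
\sum_{l=0}^{h-1}d(p_l,p_{l+1})\le3\bigl(\tau_t-b(p_0)\bigr).
\]
\end{lemma}

\begin{proof}
Write $b_l=b(p_l)$, $D_l=D(p_l,p_{l+1})$, and $\theta_l=\theta(p_l,p_{l+1})$. Let $s_l$ be the step at which $p_l$ is deleted. Parents are newer than their children and survive them, so
\[
b_0\le b_1\le\cdots\le b_h\le\tau_t
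\qquad\text{and}\qquad s_0<s_1<\cdots<s_{h-1}\le t.
\]
It suffices to bound $\sum_l D_l$.

Call an index $l$ {\em late} if $b_{l+1}\ge\theta_l$, and {\em punctual} otherwise. For a late index, \eqref{eq:deadline} gives $D_l\le b_{l+1}-b_l$. The late indices therefore contribute at most $\tau_t-b_0$.

Let $l$ be punctual. Then $D_l>0$, as otherwise $\theta_l=b_l\le b_{l+1}$. The clock is below $\theta_l$ when $p_{l+1}$ arrives, and from then until step $s_l$ both $p_l$ and $p_{l+1}$ are present. By \eqref{eq:cap}, the clock does not pass $\theta_l$ during these steps. The rule ensures that $\tau_{s_l}\ge\theta_l$, so
\begin{equation}\label{eq:exact}
\tau_{s_l}=\theta_l.
\end{equation}

We claim that $\theta_l<\theta_{l'}$ for punctual indices $l<l'$. By \eqref{eq:exact}, we have $\theta_l\le\theta_{l'}$. Suppose that equality holds. Then $b_{l'}\le b_{l'+1}<\tau_{s_l}$, so $p_{l'}$ and $p_{l'+1}$ have both arrived by step $s_l$. Both are still present at the later step $s_{l'}$, and hence both lie in $B_{s_l}$. This pair has the same deadline as the pair chosen at step $s_l$, and $p_{l'}$ is newer than $p_l$. That contradicts the tie-breaking rule and proves the claim.

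To each punctual index associate the dyadic interval
\[
I_l=(\theta_l-D_l,\ \theta_l]\subseteq(b_0,\tau_t].
\]
By definition of the deadline, its left endpoint is the least multiple of $D_l$ that is at least $b_l$. Suppose that $I_l$ and $I_{l'}$ intersect, where $l<l'$. Intersecting dyadic intervals are nested, and $\theta_l<\theta_{l'}$, so $I_l\subsetneq I_{l'}$. The left endpoint $a$ of $I_{l'}$ is then a multiple of $D_l$, and
\[
b_l\le b_{l'}\le a\le\theta_l-D_l.
\]
By minimality, $a=\theta_l-D_l$.

Thus all the intervals contained in a given maximal one share its left endpoint. Their right endpoints are distinct, so their lengths are distinct powers of two, and these sum to at most twice the length of the maximal interval. The maximal intervals are disjoint. The punctual indices therefore contribute at most $2(\tau_t-b_0)$.
\end{proof}

Fix a sequence of $n$ requests and an optimal schedule for it. Let $O_t$ be the cost of its first $t$ steps, so that $O_0=0$ and $O_n=\OPT$. Assign each node an {\em owner}: an initial node belongs to the server at whose starting point it was placed, and $v_t$ belongs to the server that serves $r_t$.

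\begin{lemma}\label{lem:confine}
We have $\OPT_\cK\le\OPT+6k\tau_n$.
\end{lemma}

\begin{proof}
Give each offline server a token, starting at its node of $X_0$. In step $t$, first move the token of the owner of $v_t$ to $v_t$. Then move all tokens on the deleted node to its parent. The tokens form a confined schedule.

Fix a server. Let $p$ be its node of $X_0$ or a request that it serves, and let $v_t$ be the next request that it serves. Between these two visits, its token follows parents from $p$ until the end of step $t-1$. By Lemma \ref{lem:drift}, it travels a distance
\[
\lambda\le3\bigl(\tau_{t-1}-b(p)\bigr)=3\bigl(b(v_t)-b(p)\bigr).
\]
Its move to $v_t$ then costs at most $\lambda+d(p,v_t)$. The total between the two visits is thus at most $d(p,v_t)+6(b(v_t)-b(p))$. After the last such visit, say to $p'$, the token travels at most $3(\tau_n-b(p'))$.

The birth times telescope, so each token pays at most $6\tau_n$ more than its server. Summing over the $k$ servers gives the result.
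\end{proof}

It remains to bound the clock. It can advance only when the stored points are far apart compared with their ages, and this forces the offline servers to have moved recently.

\begin{lemma}\label{lem:clock}
For every $m\ge k$ and every $t$, we have $\tau_t\le4O_t$.
\end{lemma}

\begin{proof}
We use induction on $t$. The case $t=0$ is trivial, as is any step with $\tau_t=\tau_{t-1}$. Suppose that $\tau_t>\tau_{t-1}$. Since $|B_t|>k$, two nodes $p\prec q$ of $B_t$ have the same owner. Put $i=i(p)$. That server traveled from $p$ to $q$ after step $i$, so $d(p,q)\le O_t-O_i$. By \eqref{eq:cap} and \eqref{eq:deadline},
\[
\tau_t\le\theta(p,q)\le\tau_{i-1}+4(O_t-O_i).
\]
We have $\tau_{i-1}\le4O_i$, by induction if $i\ge1$ and trivially if $i=0$. Hence $\tau_t\le 4O_t$.
\end{proof}

When there are few distance scales, a larger memory slows the clock.

\begin{lemma}\label{lem:slow}
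Suppose that all nonzero distances lie in $[1,\Delta]$. Put $L=\lceil\log_2(4\Delta)\rceil$, and let $m=L(k+h)$ for an integer $h\ge1$. Then $\tau_t\le(8/h)\,O_t$ for every $t$.
\end{lemma}

\begin{proof}
As before, we use induction and may assume that $\tau_t>\tau_{t-1}$. Define the {\em age} of $p\in B_t$ to be $a(p)=\tau_t-b(p)>0$. By \eqref{eq:cap} and \eqref{eq:deadline},
\[
a(p)\le4d(p,q)\qquad\text{for all }p\prec q\text{ in }B_t.
\]
So the nodes of $B_t$ are at nonzero distances from each other. Also, the oldest node has age at most $4\Delta$, and hence so do all the others.

Put a node in class $0$ if its age is at most $2$, and in class $j\in\{1,\ldots,L-1\}$ if its age lies in $(2^j,2^{j+1}]$. Two nodes of class $j$ are at distance at least $2^{j-2}$. For $j\ge1$ this follows from the last display, and for $j=0$ it holds because nonzero distances are at least $1$.

Some class $j$ contains at least $k+h$ nodes. Let $p$ be its oldest node, and put $i=i(p)$. List the nodes of this class belonging to each owner in order of arrival. These $k$ lists contain at least $h$ consecutive pairs in total. Each pair corresponds to a separate trip made after step $i$, so
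\[
O_t-O_i\ge h\,2^{j-2}\ge\frac h8\,a(p)=\frac h8\,(\tau_t-\tau_{i-1}).
\]
Combining this with the inductive bound $\tau_{i-1}\le(8/h)O_i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Lemmas \ref{lem:confine} and \ref{lem:clock} give $\OPT_\cK\le(24k+1)\OPT$. For the second part, apply Lemmas \ref{lem:confine} and \ref{lem:slow} with $h=\lceil48k/\varepsilon\rceil$.
\end{proof}

\section{Serving each request in time polynomial in $k$}\label{sec:poly}

We now replace the table of work function values by a tree. Theorem \ref{thm:poly} follows from the next lemma and the bound $\OPT_\cK\le25k\cdot\OPT$ of Theorem \ref{thm:embed}.

\begin{lemma}\label{lem:tree}
Given online a linear width-$k$ composition sequence $\cK$, one can serve the requests deterministically at cost at most
\[
14k^3\,\OPT_\cK+13k^4\diam(X_0).
\]
The algorithm stores the $k$ active points and $O(k)$ numbers, and takes time $k^{O(1)}$ per request.
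\end{lemma}

The algorithm maintains an edge-weighted tree $T$ whose vertices are nodes. The active nodes are {\em marked}, and the locations of unmarked vertices are not stored. It also maintains $k$ {\em virtual servers} $y_1,\ldots,y_k$, which may lie in the interiors of edges. The actual position in $M$ of the $i$-th server is denoted $x_i$ and is used only in the analysis.

Initially, $T$ is a star on $K_0=X_0$ with edge lengths given by $d$, and $y_i=x_i$. Step $t$ consists of four operations.

\begin{enumerate}
\item {\em Attach.} Join $v_t$ to a nearest node of $K_{t-1}$ by an edge of length $\mu_t=\min_{a\in K_{t-1}}d(a,v_t)$, and mark $v_t$.

\item {\em Repair.} Consider each pair $a,b\in B_t$ once, in nondecreasing order of $d(a,b)$. Let $e$ be a longest edge on the current $a$--$b$ path, and let $\ell$ be its length. If $\ell>2d(a,b)$, perform a {\em swap}: move the virtual servers in the interior of $e$ to one of its ends, delete $e$, and insert an edge $ab$ of length $d(a,b)$.

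\item {\em Serve.} Run Double Coverage on the virtual servers with request $v_t$. If $y_i$ is a server that arrives, serve $r_t$ with the $i$-th actual server.

\item {\em Clean.} Unmark the node of $B_t\setminus K_t$. While there is an unmarked leaf, delete it, and move the virtual servers on its edge to the other end of that edge. Then suppress each unmarked vertex of degree two, adding the lengths of its two edges.
\end{enumerate}

After cleaning, there are $k$ marked vertices and every unmarked vertex has degree at least three. So there are at most $k-2$ unmarked vertices, and $T$ has at most $2k-2$ edges throughout the next step.

The tree and the virtual servers are therefore described by $O(k)$ numbers. The set of moving servers in Double Coverage changes only when a server reaches a vertex, which happens $O(k^2)$ times per request. Each step thus takes time $k^{O(1)}$.

\begin{lemma}\label{lem:stretch}
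At all times, $d_T(a,b)\ge d(a,b)$ for all vertices $a,b$ of $T$. After the repair in step $t$, we also have $d_T(a,b)\le4k\,d(a,b)$ for all $a,b\in B_t$.
\end{lemma}

\begin{proof}
Every edge is at least as long as the $d$-distance between its ends. This holds when the edge is inserted, and suppression preserves it by the triangle inequality. The first assertion follows.

Just after the pair $a,b$ is considered, every edge on the $a$--$b$ path has length at most $2d(a,b)$. Later swaps in the same repair delete only edges longer than $2d(a,b)$, so this path survives. It has at most $2k-2$ edges.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tree}]
Fix an optimal confined schedule. Its servers, which we again call tokens, occupy marked vertices of $T$. We carry out its moves for step $t$ between repair and cleaning, and we perform the serve operation at a moment when a token is at $v_t$.

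Define $\Phi$ by \eqref{eq:phi}, with $z_1,\ldots,z_k$ the positions of the tokens. Let $W$ be the total length of $T$. To relate actual servers to virtual ones, put
\[
\lambda_i=\max\Bigl\{0,\ \max_{a\text{ marked}}\bigl(d(x_i,a)-d_T(y_i,a)\bigr)\Bigr\}.
\]
We use the nonnegative potential
\[
\Psi=\Phi+\sum_i\lambda_i+12k^3W.
\]
Initially, the matching term of $\Phi$ and all the $\lambda_i$ vanish. Moreover, $d_T(y_i,y_j)\le2\diam(X_0)$ and $W\le k\diam(X_0)$. So $\Psi\le13k^4\diam(X_0)$ at the start. We now bound the effect of each operation.

\smallskip
\noindent{\em Attach.}
Distances between existing points of $T$ do not change. If $v_t$ is joined to $a$, then
\[
d(x_i,v_t)-d_T(y_i,v_t)\le d(x_i,a)-d_T(y_i,a),
\]
so no $\lambda_i$ increases. Hence $\Psi$ increases by at most $12k^3\mu_t$.

\smallskip
\noindent{\em Swap.}
Each virtual server first moves by at most $\ell$. Since $e$ is a longest edge of the $a$--$b$ path, the cycle formed by this path and the new edge has length at most $(2k-2)\ell+\ell/2$. Exchanging two edges of a cycle changes the distance between any two points common to both trees by at most the length of the cycle.

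Consequently, every tree distance appearing in $\Phi$ or in some $\lambda_i$ changes by at most $(2k+\frac12)\ell\le3k\ell$. The increase in $\Phi+\sum_i\lambda_i$ is at most
\[
\Bigl(k^2+\binom k2+k\Bigr)\cdot3k\ell\le6k^3\ell.
\]
Meanwhile, $W$ decreases by more than $\ell/2$. So $\Psi$ does not increase.

\smallskip
\noindent{\em Token moves.}
By Lemma \ref{lem:stretch}, moving a token from $a$ to $b$ increases $\Psi$ by at most $k\,d_T(a,b)\le4k^2d(a,b)$.

\smallskip
\noindent{\em Serve.}
Suppose that Double Coverage moves a total distance $c$. Then $\sum_i\lambda_i$ increases by at most $c$, and $\Phi$ decreases by at least $c$ by Lemma \ref{lem:dc}.

Now let $y_i$ be the virtual server that has reached $v_t$. Taking $a=v_t$ in the definition of $\lambda_i$ shows that the actual cost $d(x_i,r_t)$ is at most $\lambda_i$. After the actual move we have $x_i=r_t$, and so $\lambda_i=0$ by Lemma \ref{lem:stretch}. Thus $\Psi$ decreases by at least the actual cost of the step.

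\smallskip
\noindent{\em Clean.}
Unmarking a vertex cannot increase any $\lambda_i$. The tokens are now in $K_t$, so none lies on an unmarked leaf. Retracting a leaf edge of length $\ell$ increases no distance, and hence does not increase $\Phi$. It increases $\sum_i\lambda_i$ by at most $k\ell$ and decreases $W$ by $\ell$. Suppression does not change the metric tree. So $\Psi$ does not increase.

\smallskip
Summing over all steps, the actual cost is at most
\[
13k^4\diam(X_0)+12k^3\sum_t\mu_t+4k^2\,\OPT_\cK.
\]
In step $t$, some token travels from $K_{t-1}$ to $v_t$, so $\sum_t\mu_t\le\OPT_\cK$. Since $12k^3+4k^2\le14k^3$, the lemma follows.
\end{proof}

\noindent
{\bf Size of the stored numbers.}
Suppose that all distances are integers bounded by $\Delta$. Then all deadlines and clock values are integers. By \eqref{eq:deadline} and \eqref{eq:cap}, no active node has age greater than $4\Delta$. Subtracting a multiple of $2^{\lceil\log_2\Delta\rceil}$ from the clock and all birth times does not affect the rule, so these can be kept of size $O(\Delta)$.

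In Section \ref{sec:warmup}, the stored work function values differ from each other by at most $k\Delta$, and their minimum can be subtracted. In the present section, every edge surviving a step lies between two marked vertices, so it has integer length at most $4k\Delta$ by Lemma \ref{lem:stretch}. The virtual servers stop only at integer offsets along edges. In both algorithms, $O(\log(k\Delta))$ bits per number therefore suffice, however long the request sequence is.

\end{document}
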